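\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ai}{\mathrm{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Gaps in a non-uniform magnetic field]{Spectral gaps at high energy\\ in a non-uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar magnetic Laplacian at high energy, for a bounded and possibly discontinuous field with non-zero mean. We show that any piecewise continuous variation of a constant field inside a straight strip, invariant along the strip, closes all but finitely many Landau gaps. This was conjectured by Exner and Kova\v r\'ik. For doubly periodic fields with non-zero rational flux, we prove the Bethe--Sommerfeld property for an open dense set of fields and for every non-constant trigonometric polynomial. Among positive Lipschitz periodic fields of one variable, we find exactly those that keep infinitely many gaps. The proofs reduce the counting function to a scalar symbol on a line, by a phase space localization that requires no regularity of the field.
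\end{abstract}

\maketitle

\section{Introduction}

\subsection{General framework}
Let $B$ and $V$ be real bounded measurable functions on $\R^2$. We are interested in the operator
\[
H=-\nabla_A^2+V,\qquad \nabla_A=\nabla-iA,\qquad \operatorname{curl}A=B .
\]
A \emph{gap} is a bounded component of $\R\setminus\mathrm{sp}(H)$. If $B>0$ is constant and $V=0$, the spectrum consists of the Landau levels $(2n+1)B$, so there are infinitely many gaps. We ask whether they survive a variation of the field, in two settings.

\smallskip
\noindent\textbf{(I)} \emph{Flat edges.} Here $V=0$, the field depends only on $t=x_1$, and there is $L>0$ such that
\begin{equation}\label{eq:mean}
\int_t^{t+L}B\geq1\qquad\text{for all }t\in\R .
\end{equation}
This holds if $B$ has positive lower limits at $\pm\infty$, or if $B$ is periodic with positive mean. The field may change sign.

\smallskip
\noindent\textbf{(II)} \emph{Doubly periodic fields.} Here $B$ and $V$ are periodic with respect to a lattice $\Gamma$ with cell $\Omega$. The mean $\bar B$ of $B$ is positive and $\bar B|\Omega|\in2\pi\mathbb Q$. Replacing $\Gamma$ by a sublattice, we assume that $\bar B|\Omega|\in2\pi\Z$.

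\smallskip
In both settings a bounded interval meets only finitely many spectral bands. Hence there are finitely many gaps exactly when the spectrum contains a half-line. This is the Bethe--Sommerfeld property. Negative means are covered by complex conjugation.

\subsection{Heuristics, earlier results, and motivation}

\subsubsection{Grazing orbits}
At energy $R^2$, a classical orbit is close to a circle with radius of order $R$. Near a point where it is tangent to a line $\{t=\mathrm{const}\}$, it stays within unit distance of that line over a length $R^{1/2}$. The flux through the orbit should therefore depend on its position by an amount $R^{1/2}$. This is much more than the distance between Landau levels, so the bands should overlap. For a weak periodic modulation, this broadening is known from first order perturbation theory \cite{PV}. It vanishes at a sequence of energies, and we shall see that this can keep gaps open.

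\subsubsection{Some known results}
Setting (I) goes back to Iwatsuka \cite{Iw}; see \cite{Tu,Ma} for later work. Exner and Kova\v r\'ik \cite{EK} studied the local model $B=B_0+b$, where $B_0>0$ and $b$ has compact support. They proved that the number of gaps is finite under additional conditions on $b$, such as a non-zero integral. They conjectured that this holds in general, possibly under a regularity assumption.

For periodic operators in the plane, the Bethe--Sommerfeld property is known without magnetic field \cite{PoSk,DT,HM}, and for smooth fields with zero flux \cite{Mo,Ka,PS}. For a constant field in three dimensions, see \cite{El}. We know of no corresponding result in the plane for non-zero flux. In that case it is stated in \cite[\S2]{NV} that the widths of the bands tend to zero at high energy. This describes the constant field, but we show that it fails for most other fields.

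\subsubsection{A related reduction}
Our reduction bears some resemblance to the dimensional reduction of Fournais, Helffer, Kachmar and Raymond \cite{FHKR}. They localize the momentum along a magnetic edge, so that the discontinuous field enters only through a transverse operator. They then replace that operator by a scalar symbol, from which the counting function is read off. They work at the bottom of the spectrum, while we work at high energies.

In \cite{FHKR} a single band is involved, and it is isolated by a Grushin problem. Here about $R^{1/2}$ bands are involved, so we reduce the counting function itself. We use a phase function in setting (I), and an outgoing parametrix in setting (II).

\subsection{The band functions}
In setting (I), put $a(t)=\int_0^tB$. A partial Fourier transform decomposes $H$ into the operators
\[
\mathfrak h[\sigma]=-\partial_t^2+(\sigma-a(t))^2,\qquad\sigma\in\R ,
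\]
which have compact resolvent. Let $N(R,\sigma)$ be the number of their eigenvalues below $R^2$. Let $\rho$ be the image of Lebesgue measure under $a$. Our \emph{effective symbol} is
\begin{equation}\label{eq:S}
S(R,\cdot)=s_R*\rho,\qquad s_R(y)=\frac1\pi(R^2-y^2)_+^{1/2},\qquad \widehat{s_R}(p)=\frac{RJ_1(Rp)}p ,
\end{equation}
where $J_1$ is the Bessel function.

In setting (II), magnetic Bloch theory decomposes $H$ into operators $H(k)$ with compact resolvent, where $k$ runs over the dual torus. The bands are the ranges of their ordered eigenvalues. Let $N(R,k)$ be the number of eigenvalues below $R^2$, and let $\widehat N(R,\gamma)$ be the mean over $k$ of $e^{ik\cdot\gamma}N(R,k)$.

Each $\gamma\in\Gamma\setminus\{0\}$ defines a flat edge model. Rotate the coordinates so that $\gamma=(0,|\gamma|)$, and set
\begin{equation}\label{eq:c}
b_\gamma(t)=\frac1{|\gamma|}\int_0^{|\gamma|}B(t,x_2)\dd x_2,\qquad a_\gamma(t)=\int_0^tb_\gamma .
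\end{equation}
The function $e^{i|\gamma|a_\gamma}$ is periodic, and we denote its mean value by $c_\gamma$.

In both settings the eigenvalues are continuous in the momentum. Therefore
\begin{equation}\label{eq:const}
R^2\notin\mathrm{sp}(H)\quad\Longrightarrow\quad N(R,\cdot)\text{ is constant}.
\end{equation}

\subsection{Main results}
We call $B$ \emph{piecewise continuous} if it has a locally finite set of discontinuities, with one-sided limits at each of them.

\begin{theorem}[Fields with a limit]\label{thm:local}
In setting {\rm(I)}, assume that $B$ is not constant and has a limit at $+\infty$ or at $-\infty$. If $B$ is piecewise continuous, or if $B\geq0$, then $H$ has finitely many gaps.
\end{theorem}

This proves the conjecture of \cite{EK} for every non-zero piecewise continuous $b$.

\begin{theorem}[Doubly periodic fields]\label{thm:per}
In setting {\rm(II)}, assume that one of the following holds.
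\begin{enumerate}[\rm(a)]
\item $B$ is a non-constant trigonometric polynomial.
\item For some $\gamma$, the function $b_\gamma$ is continuous and vanishes somewhere.
\item For some $\gamma$, we have $c_\gamma c_{2\gamma}\neq0$.
\end{enumerate}
Then $H$ has finitely many gaps, for every $V$. Moreover, there is $c>0$ such that every band whose lower end $E$ is large has length at least $cE^{1/4}$.

Among the fields with mean $\bar B$, condition {\rm(c)} defines an open dense set in $L^\infty(\R^2/\Gamma)$ and in each $C^r(\R^2/\Gamma)$.
\end{theorem}

Some condition is needed beyond the non-constancy of $B$.

\begin{theorem}[Exceptional fields]\label{thm:exc}
In setting {\rm(I)}, let $B$ be positive, Lipschitz, periodic and non-constant. Write the density of $\rho$ as
\[
\frac1{B(a^{-1}(y))}=\sum_{m\in\Z}\rho_me^{impy},
\]
where $2\pi/p$ is its least period. Let $\mathcal M=\{m\geq1:\rho_m\neq0\}$. Then $H$ has infinitely many gaps if and only if $\mathcal M\subset1+4\Z$ or $\mathcal M\subset3+4\Z$.
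\end{theorem}

\begin{remark}~
\begin{enumerate}[\rm i)]
\item Let $0<\varepsilon<1$. The field $1+\varepsilon\cos t$ gives finitely many gaps. If $a$ is defined by $t=a+\varepsilon\sin a$, then the analytic field $a'(t)$ gives infinitely many. Both fields also belong to setting (II), for a suitable period in $x_2$.
\item We do not treat irrational flux, and we do not characterize all the exceptional fields in setting (II).
\end{enumerate}
\end{remark}

The three theorems rest on the following result, in which $B$ is only assumed to be bounded and measurable.

\begin{theorem}[Reduction of the counting function]\label{thm:red}
Let $R\to+\infty$.
\begin{enumerate}[\rm(i)]
\item In setting {\rm(I)}, $N(R,\sigma)=S(R,\sigma)+O(R^{1/3})$ uniformly in $\sigma$.
\item In setting {\rm(II)}, for each $\gamma\in\Gamma\setminus\{0\}$,
\[
|\widehat N(R,\gamma)|=\frac{|\Omega|}{2\pi}\,|c_\gamma|\,\big|\widehat{s_R}(|\gamma|)\big|+o(R^{1/2}).
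\]
\end{enumerate}
\end{theorem}

Thus, along each lattice direction, the periodic operator is governed by the effective symbol of the averaged field. The use of Fourier coefficients of the counting function goes back to \cite{DT}; see also \cite{HM,Mo}. For smooth fields, integrals like $c_\gamma$ occur as wave trace invariants \cite{Gu,GGKW}.

\subsection{Organization}
Section~\ref{sec:flat} contains the reduction for a flat edge and proves Theorem~\ref{thm:local} except in one case. Theorem~\ref{thm:exc} is proved in Section~\ref{sec:exc}. The remaining case, in which the field has attractive edges, occupies Section~\ref{sec:edge}. In Section~\ref{sec:green} we localize the Green function of the periodic operator in phase space. Section~\ref{sec:appl} completes the proofs of Theorems~\ref{thm:red} and~\ref{thm:per}.

\section{The reduction for a flat edge}\label{sec:flat}

Sections \ref{sec:flat} to \ref{sec:edge} concern setting (I). By \eqref{eq:mean}, we have $a(t')-a(t)\geq(t'-t)/L-C$ for $t'\geq t$. In particular,
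\begin{equation}\label{eq:tb}
\rho([y,y+1])\leq C\qquad\text{for all }y.
\end{equation}
We write
\[
q(t)=R^2-(\sigma-a(t))^2,\qquad\text{so that}\qquad \pi S(R,\sigma)=\int q_+^{1/2}\dd t .
\]
Let $u\neq0$ be a real solution of $u''+qu=0$, and let $\omega>0$ be locally Lipschitz. The Pr\"ufer angle $\theta$, defined by $\tan\theta=\omega u/u'$, satisfies
\begin{equation}\label{eq:prufer}
\theta'=\omega\cos^2\theta+\frac q\omega\sin^2\theta+\frac{\omega'}{2\omega}\sin2\theta .
\end{equation}
The zeros of $u$ are the points where $\theta\in\pi\Z$, and $\theta$ crosses these values upwards.

\subsection{The counting function}

\begin{proof}[Proof of Theorem~\ref{thm:red}\,(i)]
Take $u$ square integrable near $-\infty$. By Sturm's oscillation theorem, $N(R,\sigma)$ is the number of zeros of $u$. Let $I$ be the convex hull of $\{q\geq0\}$. At most one zero lies outside $I$.

Put $m=R^{1/3}$ and $d=R-|\sigma-a|$, so that $q\geq Rd$ where $d\geq0$. On $I$ we have $d\geq-C$. By \eqref{eq:tb}, the \emph{grazing zone} $I\cap\{q\leq2m^2\}$ therefore has bounded measure.

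Choose $\omega=\max(q,m^2)^{1/2}$. Since $|q'|\leq CR$ on $\{q>0\}$, \eqref{eq:tb} gives
\[
\mathcal V:=\int_I\frac{|\omega'|}\omega\leq C\int_{\{d>0\}}\min\Big(\frac R{m^2},\frac1d\Big)\dd t\leq CR^{1/3}.
\]
As $q\leq\omega^2$, equation \eqref{eq:prufer} yields $\theta'\leq\omega+|\omega'|/\omega$. Hence
\[
N\leq\frac1\pi\int_I\omega+\mathcal V+2\leq S+CR^{1/3}.
\]

On a component $J$ of $\{q>m^2\}$ we have $\theta'\geq q^{1/2}-|\omega'|/\omega$. So $u$ has at least $\pi^{-1}\int_Jq^{1/2}-\int_J|\omega'|/\omega-1$ zeros in $J$. We keep only the components on which $q$ reaches $2m^2$. Each of them contributes at least $\log2$ to $\mathcal V$, so their number is $O(R^{1/3})$. The rest of $\{q>0\}$ lies in the grazing zone and contributes $O(m)$ to $S$. Thus $N\geq S-CR^{1/3}$.
\end{proof}

\subsection{A constraint on the gaps}
Recall that, for $x\geq1$,
\begin{equation}\label{eq:J}
J_1(x)=\Big(\frac2{\pi x}\Big)^{1/2}\cos\Big(x-\frac{3\pi}4\Big)+x^{-3/2}\sum_\pm e^{\pm ix}j_\pm(x),
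\end{equation}
where $j_\pm$ are symbols of order $0$. The cosine vanishes exactly when $e^{2ix}=i$.

\begin{proposition}\label{prop:rigid}
Let $\widehat\varphi\in C_c^\infty(0,+\infty)$ and $f=\varphi*\rho$. If $R$ is large and $R^2\notin\mathrm{sp}(H)$, then
\[
\sup_y|f(y+2R)-if(y)|\leq C_\varphi R^{-1/6}.
\]
\end{proposition}

\begin{proof}
Define $\psi$ by $\widehat\psi(p)=p^{3/2}\widehat\varphi(p)$. Since $\int\psi=0$, \eqref{eq:const} gives $\psi*N=0$. By Theorem~\ref{thm:red}\,(i), $\psi*S=O(R^{1/3})$. On the other hand, \eqref{eq:S}, \eqref{eq:J} and \eqref{eq:tb} give
\[
\psi*S(\sigma)=\Big(\frac R{2\pi}\Big)^{1/2}\Big(e^{-3i\pi/4}f(\sigma+R)+e^{3i\pi/4}f(\sigma-R)\Big)+O(R^{-1/2}).
\]
Indeed, the remainder in \eqref{eq:J} produces $R^{-1/2}$ times the convolution of $\rho$ with translates of a bounded family of Schwartz functions. Comparing the two estimates proves the claim.
\end{proof}

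\begin{proof}[Proof of Theorem~\ref{thm:local}, first part]
Replacing $B(t)$ by $B(-t)$ if necessary, we assume that $B$ has a limit $B_+$ at $+\infty$. It is positive by \eqref{eq:mean}. Suppose that $R_j^2\notin\mathrm{sp}(H)$ for a sequence $R_j\to+\infty$.

Near $+\infty$, the measure $\rho$ has a density tending to $1/B_+$. So every $f$ as in Proposition~\ref{prop:rigid} tends to $0$ at $+\infty$, and the proposition gives $f=0$. Since $\rho$ is real, $\widehat\rho$ is supported at the origin. By \eqref{eq:tb}, $\rho$ is then a multiple of Lebesgue measure, and after a dilation we may assume that
\begin{equation}\label{eq:leb}
\rho=\mathrm dy .
\end{equation}
If $B\geq0$, then $a$ is monotone, and \eqref{eq:leb} gives $a(t')-a(t)=t'-t$. This contradicts the non-constancy of $B$.
\end{proof}

A sign-changing field can satisfy \eqref{eq:leb}. For example, let $B$ equal $3,-3,3$ on the three thirds of $[0,1]$, and $1$ elsewhere. Such fields are treated in Section~\ref{sec:edge}.

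\section{Periodic fields of one variable}\label{sec:exc}

\subsection{Airy phases}
Let $Y\neq0$ be a real solution of $Y''+\tau Y=0$. For $\tau>0$, define $\theta_Y$ by $\tan\theta_Y=\sqrt\tau\,Y/Y'$, and regard it as a function of $\zeta=\frac23\tau^{3/2}$. By \eqref{eq:prufer}, $\mathrm d\theta_Y/\mathrm d\zeta=1+\sin(2\theta_Y)/(6\zeta)$. Hence
\[
\frac{\mathrm d}{\mathrm d\zeta}\Big(\theta_Y-\zeta+\frac{\cos2\theta_Y}{12\zeta}\Big)=\frac{-1+\cos4\theta_Y-6\cos2\theta_Y}{72\zeta^2}.
\]
Integrating the oscillating terms by parts, we find a constant $\theta_\infty$ such that
\begin{equation}\label{eq:airy}
\theta_Y(\zeta)=\zeta+\theta_\infty+\frac{1-6\cos2\theta_Y(\zeta)}{72\zeta}+O(\zeta^{-2}).
\end{equation}
For $Y(\tau)=\Ai(-\tau)$ we write $\theta_{\Ai}$. The classical asymptotics of the Airy function allow us to take $\theta_\infty=\pi/4$ in that case.

\subsection{The quantization rule}
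We need the Bohr--Sommerfeld rule uniformly in $\sigma$, and we include its proof.

\begin{lemma}\label{lem:BS}
Let $B$ be positive, Lipschitz and periodic. If $R^2$ is an eigenvalue of $\mathfrak h[\sigma]$, then $\operatorname{dist}(S(R,\sigma),\frac12+\Z)=o(1)$ as $R\to+\infty$, uniformly in $\sigma$.
\end{lemma}

\begin{proof}
It suffices to argue along subsequences of an arbitrary sequence of pairs $(R,\sigma)$. Let $u$ be a real eigenfunction. Define $t_\pm$ by $a(t_\pm)=\sigma\pm R$, and set $\delta_\pm=(2RB(t_\pm))^{-1/3}$. On $(t_-,t_+)$ we use \eqref{eq:prufer} with $\omega=q^{1/2}$.

We have $\delta_-^2q(t_-+\delta_-\tau)\to\tau$ locally uniformly, and $uu'\geq0$ on $(-\infty,t_-]$. After normalization, $u(t_-+\delta_-\tau)$ converges in $C^1_{\rm loc}$ along a subsequence. The limit is a non-zero solution of $Y''+\tau Y=0$ that is bounded at $-\infty$, hence a multiple of $\Ai(-\tau)$. The same holds at $t_+$ after a reflection. So for fixed $T\geq1$, the points $t_\pm^T=t_\pm\mp\delta_\pm T$ satisfy
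\[
\mp\theta(t^T_\pm)\equiv\Big|\int_{t_\pm}^{t_\pm^T}\omega\Big|+\frac\pi4+O(T^{-3/2})+o(1)\pmod\pi .
\]

Between these points, put $g=\omega'/(2\omega^2)$. Then
\[
\theta'-\omega=g\omega\sin2\theta=g\,\theta'\sin2\theta-g^2\omega\sin^22\theta .
\]
Let $d$ be the distance to $\{t_-,t_+\}$. We have $q\asymp Rd$ and $|q'|+|q''|\leq CR$. Hence $|g|\leq CR^{-1/2}d^{-3/2}$ and $|g'|+g^2\omega\leq CR^{-1/2}(d^{-3/2}+d^{-5/2})$. An integration by parts shows that
\[
\int_{t_-^T}^{t_+^T}(\theta'-\omega)=O(T^{-3/2})+O(R^{-1/3}).
\]
Thus $\pi S\equiv\pi/2+O(T^{-3/2})+o(1)$ modulo $\pi$, and $T$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
Suppose that $R_j^2\notin\mathrm{sp}(H)$ with $R_j\to+\infty$. We may assume that $e^{2ipR_j}$ has a limit $\xi$. Apply Proposition~\ref{prop:rigid} with $\widehat\varphi$ supported near $mp$. This gives $\xi^m=i$ for all $m\in\mathcal M$. Since $2\pi/p$ is the least period, $\gcd\mathcal M=1$. So $\xi$ is a power of $i$, and necessarily $\xi=\pm i$. These two values give the two stated inclusions.

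Conversely, assume one of the inclusions. There is then a sequence $R_j\to+\infty$ with $e^{2impR_j}=i$ for all $m\in\mathcal M$. If $|R-R_j|\leq C/R_j$, then \eqref{eq:S} and \eqref{eq:J} give
\[
\Big|S(R,\sigma)-\frac{\rho_0R^2}2\Big|\leq C'R^{-1/2}\sum_{m\in\mathcal M}|\rho_m|m^{-1/2}=O(R^{-1/2}).
\]
For $C$ large, this window contains an interval on which $\rho_0R^2/2$ is within $1/4$ of an integer. By Lemma~\ref{lem:BS}, for large $j$ no $\mathfrak h[\sigma]$ has an eigenvalue $R^2$ with $R$ in that interval. Since $\mathrm{sp}(H)$ is unbounded, there are infinitely many gaps.
\end{proof}

\section{Attractive edges}\label{sec:edge}

We now finish the proof of Theorem~\ref{thm:local}. The field is piecewise continuous, takes negative values, is positive near $+\infty$, and satisfies \eqref{eq:leb}. The parameter $R$ tends to infinity along a sequence with $R^2\notin\mathrm{sp}(H)$.

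The effective symbol is now independent of $\sigma$. We shall see that $B$ jumps from a positive to a negative value, as on the attractive edge of \cite{FHKR}. The states bound to such an edge will contradict \eqref{eq:const}.

\subsection{The highest edge}
For every interval $J$, we have $|J|\leq\rho(a(J))=|a(J)|\leq\int_J|B|$. So $|B|\geq1$ at each point of continuity, and $B$ changes sign only by jumps. The function $a$ has local maxima, and only finitely many of them lie above any given level.

Let $y_0$ be the highest local maximum value, and let $t_*$ be the largest solution of $a(t)=y_0$. Then $a\leq y_0$ on $(-\infty,t_*]$, and $a$ increases on $[t_*,+\infty)$. By \eqref{eq:leb},
\[
a(t)=y_0+t-t_*\qquad\text{for }t\geq t_* .
\]
The other solutions $t_1<\dots<t_J$ are local maxima, and $J\geq1$. Define the positive numbers
\[
\beta_j=B(t_j-0),\qquad\alpha_j=-B(t_j+0),\qquad s=B(t_*-0).
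\]
Applying \eqref{eq:leb} just below $y_0$ gives $s^{-1}+\sum_j(\alpha_j^{-1}+\beta_j^{-1})=1$. Hence $s>1$.

We localize the momentum by setting
\[
\sigma=y_0+R-\delta e,\qquad\delta=(2R)^{-1/3},
\]
with $e>0$ bounded. With $v=y_0-a$, we have
\begin{equation}\label{eq:scaled}
-\delta^2q=\frac v\delta-e+\delta^2(v-\delta e)^2 .
\end{equation}
In the variable $\tau=(t-t_j)/\delta$, the operator $\delta^2(\mathfrak h[\sigma]-R^2)$ thus approaches $\mathfrak a_j-e$, where
\[
\mathfrak a_j=-\partial_\tau^2+\beta_j\tau_-+\alpha_j\tau_+,\qquad\tau_\pm=\max(\pm\tau,0).
\]
Near $t_*$, the limiting equation is $U''+(e+\tau_+-s\tau_-)U=0$. Let $U_e$ be a non-zero solution that is bounded at $-\infty$.

\subsection{A matching condition}

\begin{lemma}\label{lem:match}
There is a real solution $Y\neq0$ of $Y''+\tau Y=0$ with the following property. For every eigenvalue $e$ of $\mathfrak a_1$, the functions $U_e$ and $Y(\cdot+e)$ are proportional on $[0,+\infty)$.
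\end{lemma}

\begin{proof}
For $t\geq t_*$ we have $q=\xi(2R-\xi)$, where $\xi=t-t_*+\delta e$. So the solution that decays at $+\infty$ is a function of $\xi$ that does not depend on $e$. After normalization and passage to a subsequence, it converges in the variable $\xi/\delta$ to a solution $Y\neq0$ of $Y''+\tau Y=0$.

Suppose that the conclusion fails at an eigenvalue $e_0$ of $\mathfrak a_1$. We cut the line at a fixed point $t_b\in(t_J,t_*)$.

On $(t_b,+\infty)$, impose $u'(t_b)=\varrho u(t_b)$ with $\varrho\in[0,+\infty]$. The solution with this boundary condition satisfies $uu'\geq0$ on $[t_b,t_*-C\delta]$. As in Lemma~\ref{lem:BS}, its normalized rescaling at $t_*$ converges to a multiple of $U_e$. The convergence is uniform in $\varrho$ and locally uniform in $e$. Therefore, for small $\varepsilon$ and large $R$, the number $R^2$ is not an eigenvalue for any $\varrho$ and any $e\in[e_0-\varepsilon,e_0+\varepsilon]$. By continuity, the number $n_R$ of eigenvalues below $R^2$ is the same for all these $\varrho$ and $e$. This includes the Dirichlet and Neumann conditions.

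On $(-\infty,t_b]$ we have $v\geq c\min(1,\min_j|t-t_j|)$. Use \eqref{eq:scaled} and the IMS formula, with cutoffs at distance $\delta^{1/2}$ from the $t_j$. The localization error in $\delta^2\mathfrak h[\sigma]$ is $O(\delta)$, and away from the $t_j$ the potential \eqref{eq:scaled} is at least $c\delta^{-1/2}-e$. Hence each eigenvalue of $\delta^2(\mathfrak h[\sigma]-R^2)$ on this half-line converges to the corresponding eigenvalue of $\bigoplus_j\mathfrak a_j-e$. This holds for both the Dirichlet and the Neumann condition.

Let $n(e)$ count the eigenvalues of $\bigoplus_j\mathfrak a_j$ below $e$, and choose $\varepsilon$ so that $e_0\pm\varepsilon$ are not eigenvalues. Dirichlet--Neumann bracketing gives $N(R,\sigma)=n(e)+n_R$ for $e=e_0\pm\varepsilon$ and large $R$. Since $n(e_0+\varepsilon)>n(e_0-\varepsilon)$, this contradicts \eqref{eq:const}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:local}]
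Write $\alpha=\alpha_1$, $\beta=\beta_1$ and $\zeta=\frac23e^{3/2}$. For $\nu>0$, put $\vartheta_\nu=\theta_{\Ai}(\zeta/\nu)$. By scaling, the solution of $U''+(e+\nu\tau)U=0$ that is bounded at $-\infty$ satisfies $\sqrt e\,U(0)/U'(0)=\tan\vartheta_\nu$.

So $e$ is an eigenvalue of $\mathfrak a_1$ if $\vartheta_\alpha+\vartheta_\beta=\pi n$ with $n\in\Z$. For each large $n$ this equation has a solution $\zeta=\zeta_n$. With $T=\alpha^{-1}+\beta^{-1}$, \eqref{eq:airy} gives
\[
T\zeta_n=\pi\Big(n-\frac12\Big)-\frac{(\alpha+\beta)(1-6\cos2\vartheta_\alpha)}{72\zeta_n}+O(n^{-2}).
\]
Lemma~\ref{lem:match} says that $\theta_Y(\zeta_n)\equiv\vartheta_s$ modulo $\pi$. By \eqref{eq:airy} again,
\[
\Big(1-\frac1s\Big)\zeta_n\equiv\frac\pi4-\theta_\infty+\frac{(s-1)(1-6\cos2\vartheta_s)}{72\zeta_n}+O(n^{-2}).
\]
Put $r=(1-s^{-1})/T>0$. Combining the two relations, we get
\[
\pi rn-\frac{X_n}{72\zeta_n}\equiv\mathrm{const}+O(n^{-2})\pmod\pi,
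\]
where
\[
X_n=r(\alpha+\beta)(1-6\cos2\vartheta_\alpha)+(s-1)(1-6\cos2\vartheta_s).
\]
The sequence $X_n$ is bounded, so $\pi rn$ converges modulo $\pi$. Hence $r\in\Z$, and then $X_n\to0$.

However, $\cos2\vartheta_\nu=-\sin\big(\pi(2n-1)/(T\nu)\big)+o(1)$, and the Ces\`aro means of this sequence tend to $0$ for every $\nu>0$. So the Ces\`aro means of $X_n$ tend to $r(\alpha+\beta)+s-1>0$. This is a contradiction.
\end{proof}

\section{Localization of the Green function}\label{sec:green}

From now on we work in setting (II). We choose $A=A_0+A_1$, where $A_0(x)=\frac12\bar B(-x_2,x_1)$ and $A_1$ is periodic and divergence free. Then $A_1\in W^{1,p}_{\rm loc}$ for all $p<\infty$. Let $R$ be large, and set
\[
z=R^2+i\eta,\qquad\eta\geq R^{1/3},\qquad\kappa=\sqrt z,\qquad K=|\kappa|,\qquad\mu=\Im\kappa>0 .
\]
Then $\Re\kappa\asymp K$, $\eta\asymp K\mu$ and $K\leq C\eta^3$. Constants, and quantities written $o(1)$ as $R\to+\infty$, are uniform in $\eta$. They may depend on a fixed length $L\geq1$. The symbol $\E$ denotes the mean over $y\in\Omega$.

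Let $G_z(x,y)$ be the kernel of $(H-z)^{-1}$. By elliptic regularity and the Combes--Thomas estimate, $G_z(\cdot,y)$ belongs to $H^2_{\rm loc}(\R^2\setminus\{y\})$ and decays exponentially. The free kernel $g(r)=\frac i4H_0^{(1)}(\kappa r)$ satisfies
\begin{equation}\label{eq:g}
|g|\leq\frac{Ce^{-\mu r}}{(Kr)^{1/2}},\qquad |g'|^2\leq C\Big(\frac Kr+\frac1{r^2}\Big)e^{-2\mu r}.
\end{equation}
Moreover, $|g'-i\kappa g|\leq CK^{-1/2}e^{-\mu r}$ for $r\geq1$.

\subsection{A parametrix}
We multiply $g$ by a magnetic phase, as in \cite{CN}, after smoothing the potential at the scale $\varepsilon=K^{-1/2}$. Let $A^\varepsilon$ and $B^\varepsilon$ be obtained with a radial mollifier at this scale. The field $\alpha=A-A^\varepsilon$ is periodic, uniformly bounded and divergence free. Since $B\in L^2(\Omega)$, Parseval's formula and dominated convergence give
\begin{equation}\label{eq:moll}
\varepsilon^{-1}\|\alpha\|_{L^2(\Omega)}+\|\nabla\alpha\|_{L^2(\Omega)}+\varepsilon\|\nabla B^\varepsilon\|_{L^2(\Omega)}=o(1).
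\end{equation}
Define
\[
u_y(y+h)=e^{i\phi_y(y+h)}g(|h|),\qquad\phi_y(y+h)=\int_0^1A^\varepsilon(y+sh)\cdot h\dd s+\alpha(y)\cdot h .
\]

\begin{lemma}\label{lem:param}
We have $(H-z)u_y=\delta_y+e_y$ with $e_y\in L^2_{\rm loc}$, and
\[
\E\,|e_y(y+h)|^2\leq o(1)\,|h|^{-1}e^{-2\mu|h|}\qquad\text{for }0<|h|\leq L .
\]
\end{lemma}

\begin{proof}
Put $h^\perp=(-h_2,h_1)$. At the point $y+h$ we have
\[
Z:=A-\nabla\phi_y=\Big(\int_0^1sB^\varepsilon(y+sh)\dd s\Big)h^\perp+\alpha(y+h)-\alpha(y).
\]
This is bounded for $|h|\leq L$. Since $h^\perp\cdot\nabla g=0$,
\[
e^{-i\phi_y}e_y=2i\big(\alpha(y+h)-\alpha(y)\big)\cdot\nabla g+\big(i\operatorname{div}Z+|Z|^2+V\big)g .
\]
This belongs to $L^2_{\rm loc}$, because $\alpha$ is H\"older continuous. By \eqref{eq:moll},
\[
\E|\alpha(y+h)-\alpha(y)|^2\leq o(1)\min(|h|^2,K^{-1}).
\]
Also $\operatorname{div}Z=\int_0^1s^2h^\perp\cdot\nabla B^\varepsilon(y+sh)\dd s$, so $\E|\operatorname{div}Z|^2\leq o(1)K|h|^2$. The lemma now follows from \eqref{eq:g}.
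\end{proof}

If $\chi\in C_c^\infty$ equals $1$ near $y$, then
\begin{equation}\label{eq:res}
G_z(\cdot,y)=\chi u_y-(H-z)^{-1}\big(\chi e_y+[H,\chi]u_y\big).
\end{equation}
In particular, near $y$ the function $G_z(\cdot,y)$ differs from $u_y$ by an $H^2$ function.

\subsection{Localization in momentum}
The next lemma says that the Green function is concentrated on outgoing radial momenta. The multiplier is of the kind used by Ikebe and Sait\=o \cite{IS}. Only $\|B\|_\infty$ and $\|V\|_\infty$ enter the estimates.

\begin{lemma}\label{lem:rad}
Let $u=G_z(\cdot,y)$, $r=|\cdot-y|$, $\omega_y=\nabla r$ and $\mathscr D(y)=\eta\|u\|^2$. Then
\begin{align}
\|ru\|&\leq C\mu^{-1}\|u\|,\label{eq:a}\\
\|\nabla_Au-i\kappa\omega_yu\|_{L^2(1\leq r\leq L)}&\leq C\big(\mu^{-1}+(1+\mu)^{1/2}\big)\|u\|,\label{eq:b}\\
\int_{r\leq L}r|u|^2&\leq CK^{-1}\mathscr D(y).\label{eq:cc}
\end{align}
\end{lemma}

\begin{proof}
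Test the equation against $r^2\bar u$. The real part gives $\|r\nabla_Au\|\leq C(K\|ru\|+\|u\|)$. The imaginary part gives $\eta\|ru\|^2\leq2\|u\|\|r\nabla_Au\|$. Since $\eta\leq K^2$, we obtain \eqref{eq:a}.

Use polar coordinates $(r,\vartheta)$ centered at $y$. The covariant derivatives satisfy $[\nabla_r,\nabla_\vartheta]=-irB$. Put $f=r^{1/2}u$ and $p=\nabla_rf-i\kappa f$. For $r>0$, the equation reads
\[
\nabla_rp+i\kappa p+r^{-2}\big(\nabla_\vartheta^2f+\tfrac14f\big)=Vf .
\]
Multiply by $m\bar p$, where $m=r^2/(1+r)$. Take the real part and integrate with respect to $\mathrm dr\,\mathrm d\vartheta$. In the angular term, integrate by parts and use $\nabla_\vartheta p=(\nabla_r-i\kappa)\nabla_\vartheta f+irBf$. With $n=\frac12(1+r)^{-2}+\mu(1+r)^{-1}$, the result is
\[
\int\Big(\frac{m'}2+\mu m\Big)|p|^2+\int n|\nabla_\vartheta f|^2
\leq\frac14\int n|f|^2+C\int m|f|\Big(|p|+\frac{|\nabla_\vartheta f|}r\Big).
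\]
The boundary terms at infinity vanish by exponential decay. Those at the origin vanish along a sequence $r\to0$, because $r|\nabla_Au|^2+r^{-1}|u|^2$ is integrable near $y$ by \eqref{eq:res}.

Put
\[
W^2=\int\Big(\frac{r|p|^2}{1+r}+\frac{|\nabla_\vartheta f|^2}{(1+r)^2}\Big)\dd r\dd\vartheta .
\]
As $m'\geq r/(1+r)$, we have shown that $W^2\leq C(1+\mu)\|u\|^2+C\|ru\|W$. By \eqref{eq:a},
\[
W^2\leq C(\mu^{-2}+1+\mu)\|u\|^2 .
\]
This implies \eqref{eq:b}. Since $K\leq C\eta^3$, it also implies $W^2\leq CK\mathscr D$.

Finally, $\operatorname{div}\Im(\bar u\nabla_Au)=-\eta|u|^2$ away from $y$. Integrating outside the circle of radius $r$, we get
\[
\Re\kappa\int|f|^2\dd\vartheta+\Im\int\bar fp\dd\vartheta\leq\mathscr D .
\]
Hence $K\int|f|^2\dd\vartheta\leq C\mathscr D+CK^{-1}\int|p|^2\dd\vartheta$. Multiplying by $r$ and integrating over $(0,L)$ gives \eqref{eq:cc}.
\end{proof}

\begin{lemma}\label{lem:dos}
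We have $\E\,\mathscr D\leq C$.
\end{lemma}

\begin{proof}
In \eqref{eq:res}, take $\chi$ radial about $y$, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Put $U=\chi u_y$, $\tilde u=U-u$ and $f=(H-z)\tilde u=\chi e_y+[H,\chi]u_y$.

By \eqref{eq:g}, we have $\|U\|^2\leq C\min(K^{-1},\eta^{-1})$. The commutator term has norm $O(K^{1/2})$ and is supported in $\{1\leq r\leq2\}$. Using \eqref{eq:cc}, we get
\[
\eta\|\tilde u\|^2\leq|\langle f,U\rangle|+|\langle f,u\rangle|\leq C(1+\|\chi e_y\|)(1+\mathscr D^{1/2}).
\]
Thus $\mathscr D\leq C(1+\|\chi e_y\|^2)$, and Lemma~\ref{lem:param} concludes the proof.
\end{proof}

\subsection{Reduction to a segment}

\begin{proposition}\label{prop:seg}
Fix $\gamma\neq0$, and let $\Phi(y)=\int_0^1A(y+s\gamma)\cdot\gamma\dd s$. Then
\[
\E\big|G_z(y+\gamma,y)-e^{i\Phi(y)}g(|\gamma|)\big|\leq\frac{o(1)}{K^{1/2}(1+\mu)^2}+\frac{C(1+\mu^{-1})e^{-\mu/2}}{(K\eta)^{1/2}} .
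\]
\end{proposition}

\begin{proof}
Put $x=y+\gamma$. Let $r_x$ and $r_y$ be the distances to $x$ and $y$, with gradients $\omega_x$ and $\omega_y$. In \eqref{eq:res}, take $\chi=\chi_0(r_x+r_y)$, where $\chi_0$ equals $1$ below $|\gamma|+2$ and $0$ above $|\gamma|+3$. The level lines of $\chi$ are ellipses with foci $x$ and $y$. On the support of $\nabla\chi$ we therefore have
\begin{equation}\label{eq:ell}
r_x\geq1,\qquad r_y\geq1,\qquad\nabla\chi\cdot(\omega_x-\omega_y)=0 .
\end{equation}

The function $v=G_z(x,\cdot)$ is the Green function with pole $x$ for the potential $-A$. So Lemmas~\ref{lem:rad} and~\ref{lem:dos} apply to it. Evaluating \eqref{eq:res} at $x$ and integrating by parts gives
\[
u_y(x)-G_z(x,y)=\int\chi e_yv+\int\nabla\chi\cdot(u_y\nabla_{-A}v-v\nabla_Au_y).
\]

In the last integral, $\nabla_Au_y=i\kappa\omega_yu_y+O(K^{-1/2}e^{-\mu})$. Also $\nabla_{-A}v-i\kappa\omega_xv$ is controlled by \eqref{eq:b}. The two terms containing $\kappa$ cancel by \eqref{eq:ell}. So this integral is at most
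\[
CK^{-1/2}e^{-\mu}\big(\mu^{-1}+(1+\mu)^{1/2}\big)\|v\|.
\]
Since $\E\|v\|^2\leq C/\eta$, this gives the second term of the claimed bound.

Consider the first integral. If $\mu\leq1$, we bound it by $\|r_x^{-1/2}\chi e_y\|\,\|r_x^{1/2}v\|_{L^2(\operatorname{supp}\chi)}$. By Lemma~\ref{lem:param}, \eqref{eq:cc} and Lemma~\ref{lem:dos}, its mean is $o(1)K^{-1/2}$. If $\mu\geq1$, we use $r_x+r_y\geq|\gamma|$ to bound it by
\[
C\big(\|r_y\chi e_y\|\|v\|+\|\chi e_y\|\|r_xv\|\big).
\]
By Lemma~\ref{lem:param}, \eqref{eq:a} and Lemma~\ref{lem:dos}, its mean is at most $o(1)\mu^{-3/2}\eta^{-1/2}=o(1)K^{-1/2}\mu^{-2}$.

Finally, $\E|\phi_y(x)-\Phi(y)|=o(1)$ by \eqref{eq:moll}. In view of \eqref{eq:g}, replacing $u_y(x)$ by $e^{i\Phi(y)}g(|\gamma|)$ produces an admissible error.
\end{proof}

\section{Spectral applications in the periodic case}\label{sec:appl}

\subsection{Fourier coefficients of the counting function}
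The magnetic translations
\[
T_\gamma u(x)=\pm e^{-iA_0(\gamma)\cdot x}u(x+\gamma)
\]
commute with $H$. Since the flux lies in $2\pi\Z$, the signs can be chosen so that they form a representation of $\Gamma$. The operator $H(k)$ acts on the functions with $T_\gamma u=e^{ik\cdot\gamma}u$.

Write $\E_k$ for the mean over $k$. If $F$ is bounded and $F(\lambda)=O(\lambda^{-2})$ at $+\infty$, then $F(H)$ has a continuous kernel. Taking the trace per cell of $T_\gamma F(H)$ gives
\begin{equation}\label{eq:trace}
\E_k\big(e^{ik\cdot\gamma}\operatorname{Tr}F(H(k))\big)=\pm\int_\Omega e^{-iA_0(\gamma)\cdot y}F(H)(y+\gamma,y)\dd y .
\end{equation}
For $\gamma=0$, this formula and Lemma~\ref{lem:dos} give
\begin{equation}\label{eq:window}
\E_k\operatorname{Tr}\frac{\eta^2}{(H(k)-R^2)^2+\eta^2}=\eta\int_\Omega\mathscr D\leq C\eta\qquad\text{for }\eta\geq R^{1/3}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:red}\,(ii)]
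Put $\eta_0=R^{1/3}$ and
\[
F(\lambda)=\frac12-\frac2\pi\arctan\frac{\lambda-R^2}{\eta_0}+\frac1\pi\arctan\frac{\lambda-R^2}{2\eta_0}.
\]
Then
\[
|F(\lambda)-\mathbf 1_{\lambda<R^2}|\leq\frac{C\eta_0^2}{(\lambda-R^2)^2+\eta_0^2}.
\]
By \eqref{eq:window}, the left side of \eqref{eq:trace} equals $\widehat N(R,\gamma)+O(R^{1/3})$. In the same way, the Fourier transform shows that
\[
F(-\Delta)(y+\gamma,y)=\frac{RJ_1(R|\gamma|)}{2\pi|\gamma|}+O(R^{1/3}).
\]

Let $w=2$ on $[\eta_0,2\eta_0]$, and $w=1$ on $(2\eta_0,+\infty)$. With $z=R^2+i\eta$, we have
\[
F(\lambda)=\frac12-\frac1{2\pi}\int_{\eta_0}^\infty w(\eta)\Big(\frac1{\lambda-z}+\frac1{\lambda-\bar z}\Big)\dd\eta .
\]
Hence, for $x\neq y$,
\[
F(H)(x,y)=-\frac1{2\pi}\int_{\eta_0}^\infty w(\eta)\big(G_z(x,y)+\overline{G_z(y,x)}\big)\dd\eta .
\]
For fixed $R$, this integral converges locally uniformly off the diagonal by the Combes--Thomas estimate. The same formula holds for $-\Delta$.

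We apply Proposition~\ref{prop:seg} to $\gamma$ and to $-\gamma$, and integrate in $\eta$. For $\eta\leq R^2$ we have $K\asymp R$ and $\mu\asymp\eta/R$. The two error terms then contribute $o(R^{1/2})$ and $O(R^{1/2}\eta_0^{-1/2})=O(R^{1/3})$. For $\eta\geq R^2$ we have $K\asymp\mu\asymp\eta^{1/2}$, and the contribution is $O(1)$. Therefore
\[
\widehat N(R,\gamma)=\pm\frac{RJ_1(R|\gamma|)}{2\pi|\gamma|}\int_\Omega e^{i\Phi(y)-iA_0(\gamma)\cdot y}\dd y+o(R^{1/2}).
\]

In the coordinates of \eqref{eq:c}, the phase is
\[
\Phi(y)-A_0(\gamma)\cdot y=\bar B|\gamma|y_1+\int_0^1A_1(y+s\gamma)\cdot\gamma\dd s .
\]
It depends only on $y_1$, and its derivative is $|\gamma|b_\gamma(y_1)$. So the last integral over $\Omega$ has modulus $|\Omega||c_\gamma|$.
\end{proof}

\subsection{Overlap of the bands}
We call $B$ \emph{resonant} if there is a sequence $R_j\to+\infty$ such that $e^{2iR_j|\gamma|}\to i$ for every $\gamma\neq0$ with $c_\gamma\neq0$.

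\begin{proposition}\label{prop:nonres}
If $B$ is not resonant, then $H$ has finitely many gaps, and the bound on the bands in Theorem~\ref{thm:per} holds.
\end{proposition}

\begin{proof}
By a diagonal argument, there are $c>0$ and a finite set $\Gamma_0\subset\Gamma\setminus\{0\}$ such that
\[
\max_{\gamma\in\Gamma_0}\Big|c_\gamma\cos\Big(R|\gamma|-\frac{3\pi}4\Big)\Big|\geq c\qquad\text{for all large }R .
\]
By Theorem~\ref{thm:red}\,(ii) and \eqref{eq:J}, $\max_{\gamma\in\Gamma_0}|\widehat N(R,\gamma)|\geq c'R^{1/2}$. So $N(R,\cdot)$ is not constant, and $R^2\in\mathrm{sp}(H)$ by \eqref{eq:const}.

Now let the $j$-th band be $[R^2,R^2+\ell]$. For every $k$, the integer $j-N(R,k)$ is positive and at most the number of eigenvalues of $H(k)$ in this interval. Apply \eqref{eq:window} with $\eta=\ell+R^{1/3}$. This gives $|\widehat N(R,\gamma)|\leq C(\ell+R^{1/3})$ for all $\gamma\neq0$. Hence $\ell\geq c''R^{1/2}$ for large $R$.
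\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
We show that $B$ is not resonant. Under (c) this is clear, since $i^2\neq i$.

For the other two cases, suppose that $B$ is resonant and fix a primitive $\gamma\in\Gamma$. There is $\xi$ with $|\xi|=1$ such that $\xi^m=i$ whenever $m\geq1$ and $c_{m\gamma}\neq0$. If $m_0$ is such an index, then no multiple of $4m_0$ is one. So there is $M\geq1$ with $c_{nM\gamma}=0$ for all $n\geq1$.

The function $b=b_\gamma$ has period $T=|\Omega|/|\gamma|$. Put $a=a_\gamma$ and $\Lambda=2\pi/(M|\gamma|)$. We have shown that
\begin{equation}\label{eq:unif}
\text{the image of }\mathbf 1_{[0,T)}\dd t\text{ under }a\text{ is uniform modulo }\Lambda .
\end{equation}

Assume (b), where we may take $\gamma$ primitive. If $b(t_0)=0$, then $a(t)-a(t_0)=o(|t-t_0|)$. So the image measure in \eqref{eq:unif} cannot have a bounded density. This is a contradiction.

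Assume (a). Choose $\gamma$ orthogonal to a non-zero frequency of $B$. Then $b$ is a non-constant trigonometric polynomial, and by the previous case we may assume that $b>0$. Let $X=a^{-1}$, and let $P$ be the integer $\bar BT/\Lambda$. Then \eqref{eq:unif} reads
\begin{equation}\label{eq:sum}
\sum_{j=0}^{P-1}X'(y+j\Lambda)=\frac T\Lambda>0 .
\end{equation}
The entire function $a$ has countably many critical values. Choose $y_0\in\R$ so that the vertical lines through the points $y_0+j\Lambda$ avoid them.

We claim that $X$ continues analytically along these lines. Indeed, $X'=1/b(X)$, and $|b(t)|\to\infty$ as $|\Im t|\to\infty$. So $\Im X$ stays bounded on bounded segments. Since $a(t)-\bar Bt$ is bounded on horizontal strips, $X$ stays bounded there too, which proves the claim.

The function $\Im a$ is bounded on horizontal strips. Hence $|\Im X(y)|\to\infty$ as $\Im y\to+\infty$ along each line, and so $X'(y)\to0$. This contradicts the continuation of \eqref{eq:sum}.

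It remains to prove the last assertion. Condition (c) is open, since $c_\gamma$ is continuous in $B$. Fix a primitive $\gamma$. Let $B_1\geq0$ be a smooth $T$-periodic function of $t$ with mean $\bar B$, concentrated near $T\Z$. Its primitive is constant on most of $(0,T)$, so $c_\gamma c_{2\gamma}\neq0$ for $B_1$. For any $B$ with mean $\bar B$, the product $c_\gamma c_{2\gamma}$ for the field $B+s(B_1-B)$ is analytic in $s$ and non-zero at $s=1$. It is therefore non-zero for arbitrarily small $s$.
\end{proof}

\end{document}
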